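# Higher ρ Invariants and Zoll Manifolds

Claude

*Autonomous unpublished manuscript*

A Zoll manifold is a closed connected Riemannian manifold, of dimension at least two, all of whose geodesics are closed with the same least period. The compact rank one symmetric spaces are examples. By the theorem of Bott and Samelson, a simply connected Zoll manifold has the integral cohomology ring of one of them ([Bo], [Sa], [Be, Ch. 7]; see [FLS] for this generality). It is an old question whether it must be homeomorphic to its model. For the sphere this follows from the Poincaré conjecture. This note answers the question for complex projective space, by adapting the construction of Weinberger's higher ρ invariant [We].

To see what is at stake, consider the smooth manifolds homotopy equivalent to $\mathbb{CP}^3$. There are infinitely many, with $p_1=(4+24i)x^2$ for $i\in\mathbb Z$ [MY]. Bott and Samelson argue with the homology of the loop space, which is the same for all of them. To my knowledge, none had been shown not to carry a Zoll metric. In higher dimensions there are also Arf invariants to rule out [Wa, §14C], and Pontryagin classes do not see these.

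The answer has been known under stronger hypotheses. If the injectivity radius equals the diameter (the Blaschke condition), the cut locus of each point is the base of a fibration by great circles, and Yang [Ya] and McKay [Mc] identify the manifold by studying such fibrations. Li and Song [LS] treat metrics with entire Grauert tubes. A general Zoll metric supplies neither structure.

Weinberger's idea is that a manifold with a gap in the middle of its chain complex bounds for a purely algebraic reason. Comparing this with a geometric reason for bounding gives a secondary invariant. I will use the gap in the following form.

**Definition:** A quadratic Poincaré complex over $\mathbb Z$ of dimension $2m$ is *antisimple* if its $m$-th cohomology vanishes with all coefficients.

Such a complex has no signature or Arf invariant, so it is null-cobordant. The gap enters our problem as follows. Let $M\simeq\mathbb{CP}^n$, and let $\Sigma\to M$ be the circle bundle whose total space is a homotopy $(2n+1)$-sphere. For $k<n$, the manifold $\Sigma\times_{S^1}S^{2k+1}$ has no cohomology strictly between degrees $2k$ and $2n+1$. Twist its duality by the antipodal involution. Then a hyperplane section makes it bound, in a way that records one surgery obstruction of $M$. If $M$ is Zoll, the paths shorter than half a period make it bound again, in a way that respects the gap. We will compare the two.

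**Theorem:** *A Zoll manifold that is homotopy equivalent to $\mathbb{CP}^n$ is homeomorphic to $\mathbb{CP}^n$.*

**Corollary:** *Every Zoll manifold is homeomorphic to a compact rank one symmetric space, unless it is simply connected with the cohomology ring of $\mathbb{HP}^n$ ($n\ge2$) or of the Cayley plane. In particular this holds in all dimensions not divisible by four. Every Zoll 6-manifold is diffeomorphic to $S^6$, $\mathbb{RP}^6$ or $\mathbb{CP}^3$.*

Indeed, a simply connected manifold with the cohomology ring of $\mathbb{CP}^n$ has its homotopy type. If a Zoll manifold is not simply connected, its prime geodesics are all shortest noncontractible loops. Its universal cover is then a wiedersehen manifold, and it is a round $\mathbb{RP}^m$ by the theorem of Berger, Kazdan, Weinstein and Yang (see [Be, Appendices D and E]). Finally, $S^6$ and $\mathbb{CP}^3$ have unique smooth structures [KiS].

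*Remark:* The secondary invariant used here is a version, for families, of the invariant of Browder and Livesay [BL]. For $k=0$, its relation to codimension two splitting goes back to [MY] and [LM]. The sheaf of short paths is a model of the Guillermou–Kashiwara–Schapira kernel of the geodesic flow [GKS]. For the Fubini–Study metric it is a twisted form of the Radon kernel (compare [Br]).

**Proof of theorem:** The case $n=1$ is clear and $n=2$ follows from Freedman's classification [FQ], so let $n\ge3$. Normalize the period to be $2\pi$.

We use Ranicki's algebraic cobordism [R1], written cohomologically as in [CDH]. All functors are derived, and $D$ is duality with values in the constant sheaf. A *symmetric* (resp. *quadratic*) form of degree $d$ on a complex of sheaves $E$ is a homotopy fixed point (resp. homotopy orbit) of transposition on the complex of pairings of $E$ with itself, valued in the constant sheaf shifted by $[d]$. It is *Poincaré* if $E\to DE[d]$ is an equivalence. A *Lagrangian*, or null-cobordism, is a map $V\to E$ with a null-homotopy of the restricted form which makes $V\to E\to DV[d]$ a cofibre sequence. Three standard facts will be used.

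(A) Any form $\beta$ of degree $0$ on $K$ gives a Poincaré form of degree $1$ on the cone of $\beta:K\to DK$, for which $DK$ is a Lagrangian.

(B) Two Lagrangians $V,V'$ in a Poincaré form of degree $d$ on $E$ glue to a Poincaré form of degree $d-1$ on $V\cup V':=V\times_E V'$.

(C) If the complex of pairings has no cohomology in negative degrees, a symmetric form is just an invariant class in its $H^0$.

*The surgery problem.* Give $M$ a real analytic structure and choose a homotopy equivalence $f:M\to\mathbb{CP}^n$. Orient $M$ so that $f$ has degree one. Finite maps are open and dense [GG, Ch. VII], so we may take $f$ analytic with finite fibres. By [Ha] there are subanalytic triangulations in which $f$ is simplicial and $\mathbb{CP}^0\subset\dots\subset\mathbb{CP}^n$ are subcomplexes. These are PL manifolds [SY].

Cup product and integration give $f_*\mathbb Z$ a symmetric Poincaré form of degree $0$. There is an orthogonal splitting
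$$f_*\mathbb Z=\mathbb Z\oplus\mathcal K,\qquad R\Gamma(\mathbb{CP}^n;\mathcal K)=0 .$$
We need two results of Ranicki ([R2, §§14, 18, 25]; see also [KMM]). His complexes over a simplicial complex become constructible sheaves on dualizing the chains over each dual cell.

* The cobordism group of quadratic Poincaré complexes of dimension $m$, constructible on a finite simplicial complex $K$, is naturally $H_m(K;\mathbb L)$. Here $\mathbb L$ is the periodic quadratic $L$-spectrum of $\mathbb Z$.
* The form on $\mathcal K$ has a quadratic refinement. Its class is the image of the normal invariant of $f$ under an injection $[\mathbb{CP}^n,G/Top]\to H_{2n}(\mathbb{CP}^n;\mathbb L)$.

Call a linear subspace $\Pi\subset\mathbb{CP}^n$ *generic* if it is transverse to $f$ and to a fixed Whitney stratification refining the triangulation. Restriction to such a $\Pi$ commutes with duality [KS, 5.4.13].

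**Lemma 1:** *Suppose that for each $j<n$ there is a generic $\Pi\cong\mathbb{CP}^j$ with $R\Gamma(\Pi;\mathcal K)$ null-cobordant. Then $f$ is homotopic to a homeomorphism.*

*Proof:* The hypothesis holds for $j=n$ as well. If $[\mathcal K]\neq0$, take the least $i$ such that $\mathcal K$ is cobordant to a complex $E$ supported on $\mathbb{CP}^i$. The image of $[E]$ in
$$H_{2n}(\mathbb{CP}^i,\mathbb{CP}^{i-1};\math L)=L_{2n-2i}(\mathbb Z)$$
is nonzero, and it is given by the stalk of $E$ at a generic point of $\mathbb{CP}^i$. For a generic $\Pi\cong\mathbb{CP}^{n-i}$, this stalk is $R\Gamma(\Pi;E)$, which is cobordant to $R\Gamma(\Pi;\mathcal K)$. This contradicts the hypothesis. So the normal invariant vanishes. Since $L_{2n+1}(\mathbb Z)=0$, the topological surgery sequence [KiS] finishes the proof. ∎

*Twisted sheaves.* Let $X$ be a closed connected oriented manifold and $\lambda:P\to X$ a principal circle bundle. Put $A=\mathbb Z[q,q^{-1}]$, with $\bar q=q^{-1}$. A *twisted sheaf* on $X$ is a complex of sheaves on $P$ that is locally constant along the fibres. A local section of $P$ identifies it with a complex of sheaves of $A$-modules, where $q$ is the monodromy around the fibre.

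The conjugate $\bar E$ has the opposite twist, so $\bar E\otimes_AE'$ is an ordinary sheaf of $A$-modules on $X$. A pairing of degree $d$ is a map $b:\bar E\otimes_AE\to A_X[d]$. Write $b^*$ for its conjugate transpose. For twisted sheaves, transposition will mean
$$b\longmapsto -q\,b^* .$$
The factor $q$ is how the antipodal map, which is half of the monodromy, enters the algebra.

Setting $q=1$ gives an ordinary sheaf on $X$,
$$\operatorname{sp}E=E\otimes_A\mathbb Z=\lambda_*E[1].$$
It carries forms to skew forms. These are equivalent to forms of the usual sign after an odd shift.

Let $\Gamma$ be a compact oriented manifold, possibly with boundary, with a smooth map to $P$. This trivializes the twisting over $\Gamma$, so the constant sheaf $A_\Gamma$ pushes forward to a twisted sheaf $\langle\Gamma\rangle$ on $X$. Its dual is the corresponding relative sheaf $\langle\Gamma,\partial\Gamma\rangle[\dim\Gamma-\dim X]$.

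Let $\mathcal G(X)$ be the category obtained from the sheaves $\langle\Gamma\rangle$ by finitely many shifts and cones. It is closed under $D$, biduality holds in it, and $R\Gamma(X;\operatorname{sp}E)$ is a finite complex for each of its objects $E$. We do not assume that these objects are constructible, since our metric need not be analytic.

**Lemma 2:** *On $\mathcal G(X)$, symmetrization is an equivalence from quadratic forms to symmetric forms. In particular, forms and Lagrangians have unique quadratic refinements.*

*Proof:* The cofibre of symmetrization is the Tate construction on the complex of pairings. It is an exact functor of $E$, so we may take $E=\langle\Gamma\rangle$. Up to a shift, the complex of pairings is then the $A$-dual of $R\Gamma(W;\mathcal A)$. Here $W=\Gamma\times_X\Gamma$, and $\mathcal A$ is a rank one local system of $A$-modules.

The diagonal of $W$ contributes $C_*(\Gamma)\otimes A$, with involution $q^i\mapsto-q^{1-i}$. This complex is induced from the trivial group, because $i\mapsto1-i$ has no fixed point. To treat the rest of $W$, embed $\Gamma$ in Euclidean space and sort pairs of distinct points by the first coordinate in which they differ. This filters the complement of the diagonal by finitely many locally closed sets. Each consists of two disjoint relatively open parts exchanged by the involution, so each also contributes an induced complex. The Tate construction vanishes on induced complexes. ∎

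Let $T$ be the constant sheaf $\mathbb Z$ on $P$, so that $T=\langle P\rangle[1]\in\mathcal G(X)$. Locally it is $A/(1-q)$, the cone on the form $1-q$ on $A$. This form is symmetric, since $1-q=-q(1-q^{-1})$. The pairings of degree $1$ on $T$ form the complex $R\Gamma(P;\mathbb Z)$. By (A) and (C), $T$ has a Poincaré form of degree $1$, unique up to sign. We fix the sign by the local model.

This $T$ is the object that will bound in two ways.

*The first boundary.* Let $Y\subset X$ be the zero set of a transverse section of the line bundle associated to $P$, and let $j:U=X\setminus Y\to X$. The section trivializes $P$ over $U$, so $J_Y=j_!A_U$ is a twisted sheaf. It lies in $\mathcal G(X)$, being the relative sheaf of the real oriented blow-up of $X$ along $Y$.

**Lemma 3:** *The augmentation $J_Y\to T$ is a Lagrangian.*

*Proof:* Pairings on $j_!A_U$ are the same as pairings on $A_U$ over $U$. There, (A) applied to $1-q$ provides the null-homotopy and shows that $j_!A\to T\to j_*A[1]$ is a cofibre sequence.

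At a point of $Y$ the first term is zero. The second map is the connecting map $H^0(S^1;\mathbb Z)\to H^1(S^1;A)$ of the sequence $0\to A\xrightarrow{1-q}A\to\mathbb Z\to0$, on a linking circle with monodromy $q^{\pm1}$. On this circle $H^0(S^1;A)=0$, and $1-q$ acts as zero on $H^1(S^1;A)$. So the connecting map is an isomorphism. ∎

In [We], the choice of a geometric null-cobordism leaves a homology group as indeterminacy. The next lemma says that with our transposition there is none.

**Lemma 4:** *If $E\in\mathcal G(X)$ has a Poincaré form of degree $0$, then the quadratic Poincaré complex $R\Gamma(X;\operatorname{sp}E)$ is null-cobordant.*

*Proof:* $E$ is built from finitely many sheaves $\langle\Gamma\rangle$. Choose $Y$ transverse to all of these $\Gamma$ and to their boundaries. Then the natural map
$$DE\otimes_AD\bar J_Y\to D(E\otimes_A\bar J_Y)$$
is an equivalence. By the projection formula it suffices to check this on each $\Gamma$, where transversality makes the tensor product locally an external product.

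Tensoring the conjugate of Lemma 3 with the quadratic form on $E$ therefore gives a quadratic Lagrangian
$$E\otimes_A\bar J_Y\longrightarrow E\otimes_A\bar T .$$
The twists cancel, and so do the factors $-q$ and $-q^{-1}$. So these are ordinary sheaves of $A$-modules with ordinary hermitian forms. Their global sections are finite complexes over $A$, being built from the cochains of compact manifold pairs. Hence $R\Gamma(X;E\otimes_A\bar T)$ is zero in $L_*(A)$.

The form on $\bar T$ is multiplication followed by the connecting map $\mathbb Z\to A[1]$, which is the duality of the circle. Thus $R\Gamma(X;E\otimes_A\bar T)$ is, up to shift and sign, the product of $R\Gamma(X;\operatorname{sp}E)$ with the circle. Product with the circle, $L_*(\mathbb Z)\to L_{*+1}(A)$, is injective [Sh]. ∎

*The second boundary.* Let $\Sigma\to M$ be the pullback of the Hopf bundle by $f$. Let $P\to M\times M$ be the circle bundle whose fibre at $(x,y)$ consists of the equivariant maps $\Sigma_x\to\Sigma_y$. The following lemma is the only place where the metric is used.

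**Lemma 5:** *Let $B$ be a closed connected oriented manifold with a smooth map to $M$, and pull $P$ back to $M\times B$. Then $T$ has a Lagrangian $G\in\mathcal G(M\times B)$ such that*
$$R\Gamma(M\times B;\operatorname{sp}G)\simeq C^*(B)[-2n].$$

*Proof:* We work on $M\times M$ and pull back at the end.

(i) *Short paths.* For $N$ large, let
$$\mathcal E(x_0,\dots,x_N)=N\sum_i d(x_{i-1},x_i)^2$$
be the energy of a broken geodesic. It is smooth on $\Gamma^+=\{\mathcal E<4\pi^2\}$. Put $\Gamma=\{\mathcal E\le\pi^2\}$. Parallel transport of the $N$ velocity vectors to $x_N$ identifies $\Gamma$ with a disc bundle in $TM^{\oplus N}$. The endpoint map $\Gamma^+\to M\times M$ is a submersion, and parallel transport for a connection on $\Sigma$ lifts it to $P$. Set $K=\langle\Gamma\rangle$.

The critical points of $\mathcal E$ along the fibres of the endpoint map are the geodesics. They are cut out transversally, because the mixed second derivative of $d^2$ is invertible near the diagonal. By the first variation formula and [KS, 5.4.4, 7.5.12], the microsupport of $K$ away from the zero section is the cone $\Lambda$ over
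$$\{(v,-\varphi_\pi v):v\in S^*M\},$$
and $K$ is simple along $\Lambda$. Here $\varphi_t$ is the geodesic flow.

Since $\varphi_{2\pi}$ is the identity, $\varphi_\pi(-v)=-\varphi_{-\pi}(v)=-\varphi_\pi(v)$. So $\Lambda=-\Lambda$, and $DK$ is also simple along $\Lambda$. As $S^*M$ is simply connected, $\mu hom(K,DK)$ restricts on $\Lambda$ to a shift of the constant sheaf $A$.

(ii) *Short loops.* The manifold $\Gamma^+\times_{M\times M}\Gamma^+$ consists of broken loops. Let $\mathcal E_1,\mathcal E_2$ be the energies of the two halves, $a$ their average, and $m$ their maximum. On $\{a<2\pi^2\}$, the function $a$ is the usual finite dimensional model of the energy on the free loop space (compare [Mi, §16]). It is Morse–Bott. Its critical manifolds are the constant loops $M$ at level $0$ and the prime closed geodesics $C\cong S^*M$ at level $\pi^2$.

The index of $C$ is $1$. Indeed, an iterated geodesic has an interior conjugate point of multiplicity $2n-1$, so its index is at least $3$. If $C$ had index $0$, the free loop space would be disconnected. If $C$ had index at least $2$, the free loop space would be simply connected. But it is connected, with fundamental group $\pi_2(M)=\mathbb Z$.

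We may replace $a$ by $m$. To see this, suppose that $\mathcal E_1\ge\mathcal E_2$, and that no tangent vector decreases both $a$ and $m$ to first order. Then
$$t\,d\mathcal E_1+(1-t)\,d\mathcal E_2=0$$
for some $t\in[0,1]$, with $t\ge\frac12$ if $\mathcal E_1>\mathcal E_2$. If $t$ is $0$ or $1$, the loop is constant. Otherwise both halves are geodesics, they meet without corners, and their lengths satisfy $t\ell_1=(1-t)\ell_2$. This forces $\ell_1=\ell_2$, so the loop is a critical point of $a$.

Thus, away from the critical points of $a$, there is a vector field decreasing both $a$ and $m$. Its flow retracts $\{a\le c\}$ onto $\{m\le c\}$ for every regular value $c<2\pi^2$.

Let $W=\{m\le\pi^2\}=\Gamma\times_{M\times M}\Gamma$ and $W^\circ=\{m<\pi^2\}$. We conclude that $W^\circ\simeq M$. By continuity of sheaf cohomology, $W$ has the cohomology of $M$ with $C\times[-1,1]$ attached along its boundary, for all local coefficients.

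(iii) *The form.* By Verdier duality, $H^iR\mathrm{Hom}(K,DK)$ is the homology of this last space in degree $4n-i$, with coefficients in a rank one local system of $A$-modules. The manifold $C$ is simply connected of dimension $4n-1$. So this group vanishes for $i<0$, and it is free of rank one over $A$ for $i=0$. Let $\beta:K\to DK$ be a generator.

Consider Sato's triangle [KS, §§4.3–4.4]:
$$R\Gamma(\overline{DK}\otimes_ADK)\to R\mathrm{Hom}(K,DK)\to R\Gamma(\Lambda;\mu hom(K,DK)).$$
The identification of the first term uses the external Hom formula [KS, 3.4.4]. That formula holds for $A_\Gamma$ and is preserved by proper direct image, so it holds for $K$.

By Poincaré duality, the $i$-th cohomology of the first term is the twisted homology of $W^\circ\simeq M$ in degree $4n-i$. This vanishes for $i<2n$. It follows that the shift in (i) is zero, and that $\beta$ generates $\mu hom(K,DK)$ at every point of $\Lambda$. So $\beta$ is a microlocal isomorphism along $\Lambda$ [KS, 6.1.2]. Its cone $\mathcal L$ therefore has microsupport in the zero section, and is locally constant on $P$.

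(iv) *The cone is $T$.* Restrict to $M\times\{y\}$. Over this slice $P$ is $\Sigma$, and $\Gamma$ is a disc of dimension $2nN$. The global sections of $\operatorname{sp}K$ and $\operatorname{sp}DK$ on the slice are $\mathbb Z$ and $\mathbb Z[-2n]$. Hence $H^*(\Sigma;\mathcal L)$ is $\mathbb Z$ in degrees $0$ and $2n+1$, and is zero otherwise.

Now $\Sigma$ is a homotopy $(2n+1)$-sphere, so the cohomology sheaves of the bounded complex $\mathcal L$ are constant on it. Suppose the lowest and highest nonzero ones are in degrees $s$ and $s'$. They survive to $H^s(\Sigma;\mathcal L)$ and $H^{s'+2n+1}(\Sigma;\mathcal L)$. This forces $s=s'=0$, with stalk $\mathbb Z$. Since $P$ is simply connected, $\mathcal L\simeq T$.

(v) *The symmetry.* As $\beta^*$ is also a generator, $\beta=u\beta^*$ for a unit $u=\pm q^j$. By (C) and (A), $T$ inherits a Poincaré form that is symmetric for $b\mapsto ub^*$. On the group $\mathbb Z$ of degree $1$ pairings on $T$, $q$ acts trivially and $b^*=-b$. Therefore $u=-q^j$.

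Next, take a regular value of $\partial\Gamma\to M\times M$. The stalk of $K$ there is equivalent to a finite free complex over $A$, say of Euler characteristic $\chi$. Let $\delta\in\mathbb Q(q)^\times$ be the torsion of $\beta$ on this stalk, with respect to a basis and its dual. The cone is $A/(1-q)$, so $\delta=\pm q^i(1-q)^{\pm1}$. Hence $\delta/\bar\delta$ is, up to sign, an odd power of $q$. On the other hand, $\beta=u\beta^*$ gives $\delta/\bar\delta=\pm u^{\pm\chi}$. So $j$ is odd.

Multiplying $\beta$ by a power of $q$, we arrange that $\beta=-q\beta^*$. Now (C) and (A) show that $DK$ is a Lagrangian in $T$. Replacing $\beta$ by $-\beta$ if necessary, the form on $T$ has our chosen sign.

(vi) *Pulling back.* The pullback $\Gamma_B$ of $\Gamma$ is an oriented $2nN$-disc bundle over $B$. By base change, $K$ and $DK$ pull back to $\langle\Gamma_B\rangle$ and
$$G=\langle\Gamma_B,\partial\Gamma_B\rangle[2nN-2n].$$
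These are again dual, so $G$ is a Lagrangian in $T$. The Thom isomorphism gives $R\Gamma(\operatorname{sp}G)\simeq C^*(B)[-2n]$. ∎

*Gluing the two boundaries.* Fix $0\le k<n$ and a generic $\Pi\cong\mathbb{CP}^{n-1-k}$. Let $B\cong\mathbb{CP}^k$ be its orthogonal complement. Put $X_0=\mathbb{CP}^n\times B$, with first projection $r$.

Let $P_0\to X_0$ be the circle bundle of isometries from the line $v$ to the line $w$. Orthogonal projection is a section of the associated line bundle, and it vanishes transversally along
$$H=\{(v,w):v\perp w\}.$$
Since $f$ is transverse to $\Pi$, the map $F=f\times1:M\times B\to X_0$ is transverse to $H$. Choose a smooth map $B\to M$ whose composite with $f$ is homotopic to the inclusion. The bundle of Lemma 5 is then $F^*P_0$.

On $M\times B$ we have two Lagrangians in $T$, namely $G$ and $J_{F^{-1}H}=F^*J_H$. By Lemma 4,
$$\big[R\Gamma(\operatorname{sp}G)\cup R\Gamma(\operatorname{sp}F^*J_H)\big]=0 .\tag{1}$$
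We now compute the left side in another way.

By the projection formula, the direct image of the pair $F^*J_H\to T$ is the orthogonal sum
$$(J_H\to T)\ \oplus\ (J_H\to T)\otimes r^*\mathcal K .$$
By the uniqueness in Lemma 2, this is a decomposition of quadratic pairs, where the second summand may be given the quadratic structure coming from $\mathcal K$. This point is what lets us detect Arf invariants.

Put $\mathcal J=r_*\operatorname{sp}J_H$ and $\mathcal S=r_*\operatorname{sp}T$. The map $P_0\to\mathbb{CP}^n$ is an $S^{2k+1}$-bundle, so there is a cofibre sequence
$$\mathbb Z[1]\to\mathcal S\to\mathbb Z[-2k].\tag{2}$$
Hence $R\Gamma(\mathcal S\otimes\mathcal K)=0$, and $Q=R\Gamma(\mathcal J\otimes\mathcal K)$ is a closed quadratic Poincaré complex. Equation (1) becomes
$$[V\cup V']\pm[Q]=0,\tag{3}$$
where $V=R\Gamma(\operatorname{sp}G)$ and $V'=R\Gamma(\operatorname{sp}J_H)$ are Lagrangians in $C^*(P_0)[1]$.

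The complex $V\cup V'$ has dimension $2n+2k$, and it is antisimple. Indeed, with any coefficients:

* the cohomology of $V$ lies in degrees at least $2n$, by Lemma 5;
* so does that of $V'=R\Gamma_c(X_0\setminus H)$, because $X_0\setminus H$ is a $\mathbb C^n$-bundle over $B$;
* $H^i(P_0)=0$ for $2k<i\le2n$, because $P_0$ is an $S^{2n+1}$-bundle over $B$.

Since $2k<n+k<2n$, the exact sequence
$$H^{n+k}(P_0)\to H^{n+k}(V\cup V')\to H^{n+k}(V)\oplus H^{n+k}(V')$$
shows that the middle cohomology vanishes. So (3) gives $[Q]=0$.

It remains to identify $Q$. The form on $\mathcal S$ has degree $1-2k$. Its restriction to $\mathbb Z[1]$ in (2) is uniquely null-homotopic, for degree reasons. This makes the truncation $\mathbb Z[1]$ a symmetric Lagrangian. Glue it to $\mathcal J$ to get
$$\mathcal N=\mathcal J\cup\mathbb Z[1]=\operatorname{fibre}\big(\mathcal J\to\mathbb Z[-2k]\big).$$

The projection $r$ makes $X_0\setminus H$ a $\mathbb C^k$-bundle over $\mathbb{CP}^n\setminus\Pi$. So $\mathcal J$ is the extension by zero of $\mathbb Z[-2k]$ from $\mathbb{CP}^n\setminus\Pi$. On that open set, the map to $\mathbb Z[-2k]$ is the Gysin isomorphism $H_c^{2k}(\mathbb C^k)\to H^{2k+1}(S^{2k+1})$. Therefore
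$$\mathcal N\simeq\mathbb Z_\Pi[-2k-1].$$
The pairings of degree $-2k$ on this sheaf form the complex $R\Gamma(\Pi;\mathbb Z)$. By (C), its Poincaré form is, up to sign, the one given by the fundamental class of $\Pi$.

Finally, both $\mathcal S\otimes\mathcal K$ and $\mathbb Z[1]\otimes\mathcal K$ have no cohomology. So, as quadratic Poincaré complexes,
$$Q\simeq R\Gamma(\mathcal N\otimes\mathcal K)\simeq\pm R\Gamma(\Pi;\mathcal K)[-2k-1].$$
Thus $R\Gamma(\Pi;\mathcal K)$ is null-cobordant. This holds for every $k$ with $0\le k<n$, and Lemma 1 applies.

QED

*Remark:* The integral Pontryagin class of a Zoll homotopy $\mathbb{CP}^n$ is therefore $(1+x^2)^{n+1}$. For each $n\ge3$, smoothing theory leaves only finitely many possible diffeomorphism types. Except when $n=3$, I do not know that only the standard one occurs.

*Remark:* The equality of the least periods was used in step (ii) of Lemma 5, to exclude closed geodesics shorter than $2\pi$. The theorem makes no assertion about metrics whose prime geodesics are all closed but have different lengths.

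*Final Remark:* The quaternionic and Cayley cases are not settled here. The variable $q$ comes from $H^2(M)$, which vanishes for those manifolds, and I know of no substitute there for Lemma 4.
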